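\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}

\title{Cooperative covers by matchings of polymatroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cm}{\mathcal{M}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\begin{document}
\maketitle

\begin{abstract}
A cooperative cover for simplicial complexes $C_1,\dots,C_n$ on a set $V$ consists of one face from each complex, the union of these faces being $V$. Aharoni, Berger, Chudnovsky, Havet and Jiang showed that $kb$ matching complexes of $k$-polymatroids, each coverable by $b$ faces, have a cooperative cover, and asked how sharp this is. We prove that the number of complexes needed lies between $\Omega(b\log^2k/\log\log k)$ and $O(b\log^2 k)$. The upper bound comes from a rounding theorem that does not depend on $\abs{V}$: a fractional cooperative cover of weight $t\gg\log^2k$ can be rounded to faces that cover every vertex $(1-o(1))t$ times. Here $\log^2k$ is best possible. In particular, the list chromatic number of the intersection of $k$ matroids is at most $O(\log^2k)$ times its fractional chromatic number.
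\end{abstract}

\section{Introduction}

A \emph{$k$-polymatroid} on a finite set $V$ is a nondecreasing, submodular, integer-valued function $r$ on the subsets of $V$, with $r(\emptyset)=0$ and $r(\{v\})\le k$ for all $v$. A set $M$ with $r(M)=k\abs M$ is a \emph{matching}. The matchings are the faces of a simplicial complex, the \emph{matching complex} of $r$. Three examples are the matchings of a $k$-uniform hypergraph, the common independent sets of $k$ matroids (add the rank functions), and the independent sets of a hypergraph of maximum degree $k$ (subtract from $k\abs S$ the number of edges inside $S$).

The \emph{edge covering number} $\rho(C)$ of a complex $C$, also called its chromatic number, is the least number of faces that cover $V$. Its fractional version $\rho^*(C)$ is the least real $b$ for which some random face contains each vertex with probability at least $1/b$. A \emph{cooperative cover} for complexes $C_1,\dots,C_n$ on $V$ is a choice of faces $f_i\in C_i$ that together cover $V$.

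\begin{definition}
Let $\cm_k$ be the class of matching complexes of $k$-polymatroids. Write $n_{\cm_k}(b)$ for the least $n$ such that any $n$ members of $\cm_k$ on a common vertex set, each with $\rho\le b$, have a cooperative cover.
\end{definition}

Choosing the faces at random shows that $O(b\log\abs V)$ complexes suffice. A bound that is free of $\abs V$ was obtained by topological methods.

\begin{theorem}[Theorem 5 of Aharoni, Berger, Chudnovsky, Havet and Jiang~\cite{ABCHJ}]\label{old}
For all $k$ and $b$ we have $n_{\cm_k}(b)\le kb$.
\end{theorem}

The paper \cite{ABCHJ} ends by asking how sharp Theorem~\ref{old} is. The same factor $k$ occurs in the results on a single complex. Aharoni, Berger and Ziv~\cite[Theorem~3.6]{ABZ} bounded $\rho$ in terms of $k\rho^*$ on $\cm_k$. Aharoni, Berger, Guo and Kotlar~\cite{ABGK} showed that the list chromatic number of the intersection of $k$ matroids is at most $k\rho$. There are also bounds in terms of the densities of the individual matroids, or of the polymatroid~\cite{ABGK,BCCLR}. For those a factor linear in $k$ is necessary, as affine planes show.

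In this paper we show that the factor in Theorem~\ref{old} is in fact $(\log k)^{2-o(1)}$.

\begin{theorem}\label{main}
For $k\ge3$ and $b\ge2$,
\[
\Omega\left(\frac{b\ln^2k}{\ln\ln k}\right)\le n_{\cm_k}(b)\le O\left(b\ln^2k\right),
\]
where the implied constants are absolute.
\end{theorem}

Both bounds are special cases of results on multiple covers. The first says that a fractional cooperative cover can be rounded almost without loss.

\begin{theorem}\label{rounding}
There is an absolute constant $K$ with the following property. Let $k\ge2$, $0<\varepsilon<1$ and $t\ge K\varepsilon^{-5}\ln^2(k/\varepsilon)$. Let $C_1,\dots,C_n\in\cm_k$ be complexes on $V$, and let $F_i$ be a random face of $C_i$. If
\[
\sum_{i=1}^n\Pr(v\in F_i)\ge t\quad\text{for all }v\in V,
\]
then there are faces $f_i\in C_i$ such that every vertex lies in at least $(1-\varepsilon)t$ of them.
\end{theorem}

\begin{theorem}\label{lower}
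Let $b\ge2$ and $1\le t\le\ell$ be integers with $\ell\ln(8\ell/t)\le(\ln k)^2/600$. There are $b\ell$ complexes in $\cm_k$ on a common vertex set, each with $\rho\le b$, such that for any choice of one face from each complex, some vertex lies in fewer than $t$ of the chosen faces.
\end{theorem}

The case $\ell=2t$ of Theorem~\ref{lower} shows that, for $\varepsilon=1/2$, the threshold $\ln^2k$ in Theorem~\ref{rounding} is sharp up to a constant factor.

Lists of colors give rise to a system of complexes, one for each color. Theorem~\ref{rounding} thus has the following consequence.

\begin{corollary}\label{lists}
Let $k,\varepsilon,t$ be as in Theorem~\ref{rounding}, and let $C\in\cm_k$. If every vertex has a list of at least $t\rho^*(C)$ colors, then every vertex can be given at least $(1-\varepsilon)t$ colors from its list so that each color class is a face of $C$. In particular, $\rho(C)$ and the list chromatic number of $C$ are $O(\rho^*(C)\log^2k)$.
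\end{corollary}

This replaces the factor $k$ of \cite{ABZ} and \cite{ABGK} by $O(\log^2k)$. Alon, Tuza and Voigt~\cite{ATV} proved that the fractional choice number of a graph equals its fractional chromatic number, with a number of colors per vertex that depends on the order of the graph. Corollary~\ref{lists} comes within a factor $1+\varepsilon$ of this using $O_\varepsilon(\log^2d)$ colors per vertex, where $d$ is the maximum degree.

\begin{remark}
For bipartite graphs of maximum degree $d$ we obtain $O(\log^2d)$, both for the choice number and for the number of graphs needed for a cooperative coloring. The bounds in \cite{BMS} and \cite{ABCHJ} have order $d/\log d$. Alon and Krivelevich~\cite{AK} conjectured that the choice number is $O(\log d)$, and a counterexample was recently given by Yu and Yu~\cite{YY}.
\end{remark}

A polymatroid comes with no dependency graph of bounded degree: minimal non-matchings can be arbitrarily large, and a vertex can lie in arbitrarily many of them. Our proof does not use the Local Lemma. We attach to a pair of matchings a smooth function whose Hessian at any point is dominated by that of a weighted bipartite graph. The graph changes from point to point, but to analyze the minimum of a potential we need it at one point only.

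Several ingredients have earlier sources. The smooth function combines the Lov\'asz extension~\cite{Lov} with the multilinear extension. Finding a good direction by counting dimensions goes back to Beck and Fiala~\cite{BF}, and the second-order analysis of a regularized maximum is in the spirit of Pesenti and Vladu~\cite{PV}. The idea that a concave homogeneous potential can give a logarithmic dependence on the rank is taken from work of Kathuria~\cite{Kat}. Merging solutions two at a time resembles swap rounding~\cite{CVZ}. The lower bound starts from the cube construction of \cite[Section~3]{ABCHJ}.

Section~\ref{sec:lower} contains the lower bounds. In Section~\ref{sec:conflict} we study the smooth function, and in Section~\ref{sec:pairs} we use it to merge pairs of matchings. The upper bounds are deduced in Section~\ref{sec:upper}.

\section{Systems without a cooperative cover}\label{sec:lower}

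We need two tools. The first is a consequence of reverse hypercontractivity.

\begin{theorem}[Mossel, Oleszkiewicz and Sen~\cite{MOS}]\label{mos}
Let $y$ be drawn from a product measure $\theta$ on a finite product space. Obtain $y'$ by resampling each coordinate of $y$ independently with probability $\sigma\in(0,1]$. If $\theta(X),\theta(X')\ge\beta$, then
\[
\Pr(y\in X,\ y'\in X')\ge\beta^{2/(1-\sqrt{1-\sigma})}\ge\beta^{4/\sigma}.
\]
\end{theorem}

The second replaces a Markov chain by a graph of small degree. For a matrix $P$ write $P(X,X')=\sum_{y\in X,\,y'\in X'}P(y,y')$.

\begin{lemma}\label{graph}
Let $P$ be a symmetric stochastic matrix on a finite set $\Omega$, let $0<\beta<1$, and let $d$ be a positive integer. For large $M$ there is a graph on $\Omega\times[M]$, of maximum degree at most $5d/\beta$, with the following property. Suppose that $S,S'$ are disjoint sets of nodes with no edge between them, that $S$ has at least $\beta M$ nodes over each $y\in X$, and that $S'$ has at least $\beta M$ nodes over each $y\in X'$. Then
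\begin{equation}\label{mixing}
P(X,X')\le\frac{2(\abs X+\abs{X'})}{\beta^2d}.
\end{equation}
\end{lemma}

\begin{proof}
Let each node $(y,m)$ send $d$ independent arcs. The head $(y',m')$ of an arc has $y'$ drawn from $P(y,\cdot)$ and $m'$ uniform. Fix $X,X'$ violating \eqref{mixing}. Take $S\subseteq X\times[M]$ with at least $\beta M$ nodes in each fiber, and $S''\subseteq X'\times[M]$ with at least $\beta M/2$ nodes in each fiber. The probability that no arc goes from $S$ to $S''$ is at most
\[
\exp\left(-d\beta^2MP(X,X')/2\right)\le e^{-M(\abs X+\abs{X'})}.
\]
There are at most $2^{M(\abs X+\abs{X'})}$ pairs $(S,S'')$. So, with probability tending to $1$ as $M\to\infty$, there is such an arc for all these $X,X',S,S''$.

The expected number of arcs entering a fiber is $dM$, so with probability tending to $1$ every fiber receives at most $2dM$ arcs. Then at most $\beta M/2$ nodes in each fiber have in-degree above $4d/\beta$. Delete the arcs entering these nodes, delete loops, and forget directions and multiplicities. The resulting graph is as required.
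\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $n=b\ell$, $\beta=t/(8\ell)$ and $\lambda=\ln(1/\beta)$, so that $\ln8\le\lambda\le3\ell$. Put
\[
\sigma=\sqrt{\lambda/(\ell+\lambda)},\qquad d=\bigl\lfloor e^{18\sqrt{\lambda\ell}}\bigr\rfloor+1.
\]
By hypothesis, $1+10d/\beta\le21e^{18\sqrt{\lambda\ell}+\lambda}\le e^{23\sqrt{\lambda\ell}}\le k$. Let $\Omega=[b]^{n-1}$, and let $P$ be the $(n-1)$st tensor power of the symmetric stochastic $b\times b$ matrix with entries
\[
\frac{(1-\sigma)\one_{j=j'}+\sigma/(b-1)}{1+\sigma/(b-1)}.
\]
Fix a graph on $\Omega\times[M]$ as in Lemma~\ref{graph}.

The vertex set is $V=[b]^n\times[M]$. To define $C_i$, call $x_i$ the \emph{class} of the vertex $(x,m)$. Deleting the $i$th coordinate maps $V$ onto the nodes of the graph. The preimage of a node is a \emph{line}, and it has one vertex of each class. A set is a face of $C_i$ if it has at most one vertex in each line, and any two of its vertices in adjacent lines have the same class. Each class is a face, so $\rho(C_i)\le b$.

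To see that $C_i\in\cm_k$, take for each line $T$ the function $\min(\abs{S\cap T},1)$. For each pair of adjacent lines $T,T'$ take the following function of $S\cap(T\cup T')$. It is $0$ on the empty set and $2$ on singletons. On a pair it is $4$ if the two classes agree, and $3$ otherwise. On larger sets it is $4$. Adding an element to a set of size $0$, $1$, $2$, or more, increases it by an amount in $\{2\}$, $\{1,2\}$, $\{0,1\}$, or $\{0\}$, respectively, so it is nondecreasing and submodular. The sum of all these functions gives each vertex rank at most $1+10d/\beta\le k$. Add a nonnegative modular function to make these ranks exactly $k$. A set is a matching if and only if the value of each summand on it is the sum of its values on the singletons, that is, if and only if it is a face of $C_i$.

Suppose that faces $f_i\in C_i$ cover every vertex at least $t$ times. Consider a game in which each player $i\in[n]$ names an element of $[b]$. A vertex $(x,m)$ is then drawn with independent coordinates, where $m$ is uniform and $x_i$ is uniform on the $b-1$ elements not named by player $i$. The loss of player $i$ is the probability that $(x,m)\in f_i$. Take a mixed Nash equilibrium~\cite{Nash}. In it, $x$ has a product distribution in which each coordinate takes each value with probability at most $1/(b-1)$. The losses add up to at least $t$, so some player $i$ has loss at least $t/n$.

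Let $\theta$ be the distribution on $\Omega$ of the coordinates other than $i$. Label a node with $j$ if $f_i$ contains the vertex of class $j$ in its line. Let $u_j$ be the probability that $(y,m)$ has label $j$, where $y\sim\theta$ and $m$ is uniform. We may assume $u_1\ge\dots\ge u_b$. Since player $i$ plays a best response, her loss is $(u_2+\dots+u_b)/(b-1)$. Hence
\[
u_2+\dots+u_b\ge t(b-1)/n\ge4\beta,
\]
and both $u_1+u_3+\cdots$ and $u_2+u_4+\cdots$ are at least $2\beta$. Let $S$ and $S'$ be the sets of nodes with odd and with even labels. There is no edge between them. Let $X$ be the set of $y$ over which $S$ has at least $\beta M$ nodes, and define $X'$ likewise from $S'$. Then $\theta(X),\theta(X')\ge\beta$.

Let $p(y,y')$ be the joint distribution in Theorem~\ref{mos}. Comparing coordinate by coordinate gives
\[
p(y,y')\le\left(1+\frac{\sigma}{b-1}\right)^{n}\theta(y)P(y,y')\le e^{2\sigma\ell}\theta(y)P(y,y').
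\]
As $p$ and $P$ are symmetric, $\theta(y)$ can be replaced here by $\min(\theta(y),\theta(y'))$. Let $X_s=\{y\in X:\theta(y)>s\}$, and define $X'_s$ likewise. By Theorem~\ref{mos} and \eqref{mixing},
\[
\beta^{4/\sigma}\le e^{2\sigma\ell}\int_0^\infty P(X_s,X'_s)\,ds\le e^{2\sigma\ell}\,\frac{2(\theta(X)+\theta(X'))}{\beta^2d}\le\frac{4e^{2\sigma\ell}}{\beta^2d}.
\]
Thus $\ln d\le4\lambda/\sigma+2\sigma\ell+3\lambda\le9\sqrt{\lambda(\ell+\lambda)}\le18\sqrt{\lambda\ell}$, contradicting the choice of $d$.
\end{proof}

\begin{proof}[Proof of the lower bound on $n_{\cm_k}(b)$]
For large $k$ apply Theorem~\ref{lower} with $t=1$ and $\ell=\lfloor\ln^2k/(1200\ln\ln k)\rfloor$. For bounded $k$ it is enough that $n_{\cm_k}(b)\ge b$, which is shown by the complex consisting of $b$ isolated vertices.
\end{proof}

\section{Conflict functions}\label{sec:conflict}

In this section and the next, $a$ and $b$ denote elements of two disjoint finite sets $A$ and $B$.

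\begin{definition}
A \emph{conflict function} on $(A,B)$ is a nondecreasing supermodular function $\nu\colon2^{A\cup B}\to[0,\infty)$ with $\nu(A)=\nu(B)=0$. It is \emph{$k$-bounded} if $\nu(S+v)-\nu(S)\le k$ for all $S$ and $v$.
\end{definition}

The example to keep in mind is $\nu(S)=k\abs S-r(S)$, where $A$ and $B$ are matchings of a $k$-polymatroid $r$.

Fix a smooth nondecreasing function $\phi$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $z\in\R^{A\cup B}$ and $s,s'\in\R$, let $S(z,s,s')$ be the random set that contains each $a\in A$ with probability $\phi(z_a-s)$ and each $b\in B$ with probability $\phi(z_b-s')$, independently. The \emph{energy} of $\nu$ is
\[
G_\nu(z)=\iint_{\R^2}e^{s+s'}\,\mathbb E\,\nu(S(z,s,s'))\,ds\,ds'.
\]
The integrand is at most $e^{s+s'}\nu(A\cup B)$, and it vanishes when $s\ge\max_Az_a$ or $s'\ge\max_Bz_b$. The derivatives of $\phi$ are bounded, so $G_\nu$ is smooth and can be differentiated under the integral sign.

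If $\nu$ counts the edges induced in a bipartite graph, then $G_\nu$ is a multiple of $\sum e^{z_a+z_b}$, summed over the edges. The next lemma says that, to second order, every conflict function is at least as good as a weighted graph.

\begin{lemma}\label{energy}
Let $G=G_\nu$, $g_v=\partial_vG(z)$ and $\omega_{ab}=\omega_{ba}=\partial_a\partial_bG(z)$.
\begin{enumerate}[label=(\alph*),nosep]
\item We have $\omega_{ab}\ge0$, $g_a=\sum_b\omega_{ab}$, $g_b=\sum_a\omega_{ab}$ and $G(z)=\sum_{a,b}\omega_{ab}$.
\item For all $\xi\in\R^{A\cup B}$ we have $\xi^{\mathsf T}\nabla^2G(z)\,\xi\le\sum_{a,b}\omega_{ab}(\xi_a+\xi_b)^2$.
\item As a function of the variables $e^{2z_v}$, the energy is nondecreasing, concave and homogeneous of degree $1$. It extends continuously to the closed orthant, where setting a variable to $0$ amounts to deleting the element.
\item If $\nu$ is $k$-bounded, then $G(z)\le\frac k2\sum_ve^{2z_v}$.
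\item If $G(z)=0$ for some $z$, then $\nu$ is identically $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expectation $\mathbb E\,\nu(S)$ is multilinear in the inclusion probabilities. Its mixed derivative with respect to those of two distinct elements $v,w$ is the average of
\begin{equation}\label{difference}
\nu(T+v+w)-\nu(T+v)-\nu(T+w)+\nu(T)\ge0
\end{equation}
over $T=S\setminus\{v,w\}$. As $\phi'\ge0$, we get $\partial_v\partial_wG\ge0$ whenever $v\ne w$.

Shifting $s$ gives $G(z+\tau\one_A)=e^\tau G(z)$, and the same holds for $B$. Hence $\sum_a\partial_aG=G=\sum_b\partial_bG$. Differentiating again,
\[
\sum_a\partial_v\partial_aG=g_v=\sum_b\partial_v\partial_bG\quad\text{for every }v.
\]
This proves (a). It also shows that the $A\times A$ block of the Hessian has row sums $g_a$. The quadratic form of this block is therefore
\[
\sum_ag_a\xi_a^2-\sum_{\{a,a'\}}(\partial_a\partial_{a'}G)(\xi_a-\xi_{a'})^2\le\sum_ag_a\xi_a^2=\sum_{a,b}\omega_{ab}\xi_a^2.
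\]
Adding the corresponding bound for $B$ and the term $2\sum\omega_{ab}\xi_a\xi_b$ gives (b).

A straight line in the variables $e^{2z_v}$ has the form $z_v+\frac12\ln(1+2\tau\xi_v)$. By (a) and (b), the second derivative of $G$ along it at $\tau=0$ is
\[
\xi^{\mathsf T}\nabla^2G\,\xi-2\sum_vg_v\xi_v^2\le-\sum_{a,b}\omega_{ab}(\xi_a-\xi_b)^2\le0.
\]
This is the concavity in (c). The rest of (c) follows from $g_v\ge0$, from $G(z+\tau\one)=e^{2\tau}G(z)$, and from dominated convergence.

If $\nu$ is $k$-bounded, then $\nu(S)\le k\min(\abs{S\cap A},\abs{S\cap B})$. List $A$ as $a_1,a_2,\dots$ and $B$ as $b_1,b_2,\dots$ in decreasing order of $z$. For $S=S(z,s,s')$ this minimum is at most the number of $i$ with $z_{a_i}>s$ and $z_{b_i}>s'$. So $G(z)\le k\sum_ie^{z_{a_i}+z_{b_i}}$, which gives (d). Finally, $S(z,s,s')=A\cup B$ when $s$ and $s'$ are sufficiently negative, which gives (e).
\end{proof}

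We shall also need to remove conflicts at a price. For $x\in[0,\infty)^{A\cup B}$ write $x(T)=\sum_{v\in T}x_v$, and put
\[
\nu^x(S)=\max_{T\subseteq S}\bigl(\nu(T)-x(T)\bigr).
\]
This is again a conflict function. For supermodularity, if $T_1,T_2$ are optimal for $S_1,S_2$, use $T_1\cap T_2$ for $S_1\cap S_2$ and $T_1\cup T_2$ for $S_1\cup S_2$.

\begin{lemma}\label{discount}
Suppose that $\partial_a\partial_bG_{\nu^x}(z)>0$, and let $v\in\{a,b\}$. Then for all small $\tau>0$ and all $z'$ in a fixed neighborhood of $z$,
\[
G_{\nu^{x+\tau\one_v}}(z')\le G_{\nu^x}(z')-\tau e^{z_a+z_b-4}.
\]
\end{lemma}

\begin{proof}
By symmetry let $v=a$. By hypothesis there are $s_0\in(z_a-1,z_a)$, $s_0'\in(z_b-1,z_b)$ and a possible value $T$ of $S(z,s_0,s_0')\setminus\{a,b\}$ at which the difference \eqref{difference}, for $\nu^x$ and the elements $a,b$, is positive. Let $S_0=T+a+b$. Since $\nu^x$ is nondecreasing, $\gamma:=\nu^x(S_0)-\nu^x(S_0-a)>0$.

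By supermodularity, $\nu^x(S)-\nu^x(S-a)\ge\gamma$ for all $S\supseteq S_0$. Hence raising $x_a$ by $\tau\le\gamma$ lowers $\nu^x(S)$ by exactly $\tau$ for these $S$, and it raises no value of $\nu^x$.

The coordinates of $z$ exceed $s_0$ on $S_0\cap A$ and exceed $s_0'$ on $S_0\cap B$. The same is true of all $z'$ near $z$. So $S(z',s,s')\supseteq S_0$ with probability $1$ whenever $s\le s_0-1$ and $s'\le s_0'-1$. The integral of $e^{s+s'}$ over this region is $e^{s_0+s_0'-2}>e^{z_a+z_b-4}$.
\end{proof}

\section{Pairs of matchings}\label{sec:pairs}

The next theorem is the core of the upper bound. Choosing one of $A_c$ and $B_c$ at random for every $c$ covers a vertex $v$ on average $m_v/2$ times. We show that nearly this much can be achieved at all vertices at once.

\begin{theorem}\label{pairs}
Let $k\ge2$, $0<\delta\le1/2$, and let $m$ be a positive integer with
\begin{equation}\label{mlarge}
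m\ge1200\,\delta^{-5}(\ln(km)+5)^2.
\end{equation}
For each $c$ in a finite set $\Gamma$, let $\nu_c$ be an integer-valued $k$-bounded conflict function on $(A_c,B_c)$, where $A_c,B_c\subseteq V$. Suppose that each vertex $v$ lies in $m_v\le m$ of the sets $A_c\cup B_c$. Then there are sets $I_c\subseteq A_c\cup B_c$ with $\nu_c(I_c)=0$ such that each vertex $v$ lies in at least $m_v/2-3\delta m$ of them.
\end{theorem}

The last step of the proof uses the discrete sandwich theorem.

\begin{theorem}[Frank~\cite{Frank}]\label{sandwich}
Let $p\le q$ be integer-valued set functions on a finite set, vanishing on $\emptyset$, with $p$ supermodular and $q$ submodular. Then there is an integer vector $x'$ with $p(T)\le x'(T)\le q(T)$ for all $T$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{pairs}]
Put
\[
\Lambda=\ln(km)+5,\qquad Y=\frac\Lambda\delta,\qquad\kappa=\frac{\delta}{2Y+\Lambda},\qquad\pi=\frac2{\delta m},\qquad q_v=\frac{m_v}2-2\delta m.
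\]
Then $\delta^2/(3\Lambda)\le\kappa\le1$, so \eqref{mlarge} gives $\pi\le\kappa^2/64$. On the interval $[-Y,Y+\Lambda]$ define
\[
\psi(y)=\frac{e^{\kappa(y+Y)}-1}{e^\delta-1}.
\]
This function increases from $0$ to $1$, and its derivative varies by a factor of $e^\delta\le2$. Moreover $\psi(0)\ge e^{-\delta}/(2+\delta)\ge1/2-\delta$.

\medskip\noindent\emph{States and the potential.}
A \emph{state} consists of a set $P$ of pairs $(v,c)$ with $v\in A_c\cup B_c$, together with a \emph{height} $y_{v,c}\in[-Y,Y+\Lambda]$ and a \emph{discount} $x_{v,c}\in[0,1]$ for each pair in $P$. A pair of height $Y+\Lambda$ is a \emph{top} pair. We require that for every vertex $v$,
\begin{equation}\label{state}
v\text{ is in at least $q_v$ top pairs,}\quad\text{or}\quad\sum_c\psi(y_{v,c})\ge q_v+\delta m.
\end{equation}
Here and below, sums run over pairs in $P$. In either case $v$ is in at least $q_v$ pairs of $P$.

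Given a state, let $G_c$ be the energy of the function obtained by restricting $\nu_c$ to $\{v:(v,c)\in P\}$ and applying the discounts $x_{v,c}$. For $\mu\in(0,\infty)^V$ put $z_{v,c}=y_{v,c}+\frac12\ln\mu_v$ and $x_v=\sum_cx_{v,c}$, and define
\[
H(\mu)=\sum_cG_c(z_{\cdot,c})-km\sum_v(1-x_v)\mu_v,\qquad\cl(\mu)=H(\mu)+\sum_v\ln\mu_v.
\]
The \emph{potential} of the state is $\Phi=\sup_\mu\cl(\mu)$, which may be $+\infty$.

Taking all pairs, with heights and discounts $0$, gives a state, because $m_v\psi(0)\ge q_v+\delta m$. For this state $H(\mu)\le-\frac12km\sum\mu_v$ by Lemma~\ref{energy}(d), so its potential is finite. For each $P$ the states form a compact set, on which $\Phi$ is lower semicontinuous. We may therefore choose a state that minimizes $\Phi$ and, subject to this, minimizes $\abs P$. We shall prove that all its energies vanish.

By Lemma~\ref{energy}(c), $H$ is concave, homogeneous of degree $1$ and continuous on the closed orthant, hence superadditive. If $H(\mu)\ge0$ for some nonzero $\mu\ge0$, then $H(\one+\tau\mu)\ge H(\one)$ for all $\tau>0$, and $\Phi=\infty$. So $H$ is negative away from the origin. Taking $\mu=\one_v$ gives
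\begin{equation}\label{budget}
x_v<1\quad\text{for all }v.
\end{equation}
By compactness $H(\mu)$ is at most a negative multiple of $\sum\mu_v$. So the strictly concave function $\cl$ has a unique maximizer $\mu^*\in(0,\infty)^V$.

We shall use the following observation three times.
\begin{quote}
$(*)$\ Given a neighborhood of $\mu^*$, for all sufficiently close states with the same $P$, the supremum defining $\Phi$ is attained in that neighborhood.
\end{quote}
Indeed, $\cl(\mu^*)$ exceeds the maximum of $\cl$ on a small sphere around $\mu^*$. This persists for nearby states, and $(*)$ follows by concavity.

Let $g_{v,c}$ and $\omega^c_{ab}$ be the derivatives of $G_c$ at $\mu^*$, as in Lemma~\ref{energy}, and let $g_v=\sum_cg_{v,c}$. We use coordinates $u$ given by $\mu_v=\mu_v^*e^{2u_v}$. The derivative of $\cl$ in $u_v$ vanishes at $u=0$, so
\begin{equation}\label{stationary}
2km(1-x_v)\mu_v^*=g_v+2.
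\end{equation}

\medskip\noindent\emph{First-order conditions.}
We claim that $g_{v,c}=0$ for every top pair. Suppose that $\omega^c_{ab}>0$. By \eqref{budget} we can raise $x_{a,c}$ by a small $\tau$. By Lemma~\ref{discount}, for $\mu$ near $\mu^*$ this changes $\cl(\mu)$ by at most
\[
\tau\left(km\mu_a-e^{y_{a,c}+y_{b,c}-4}\sqrt{\mu_a^*\mu_b^*}\right).
\]
By $(*)$ and the minimality of $\Phi$, the bracket is nonnegative at $\mu^*$. The same holds with $b$ in place of $a$. Multiplying the two resulting inequalities gives $y_{a,c}+y_{b,c}\le\ln(km)+4<\Lambda$. All heights are at least $-Y$, so neither $(a,c)$ nor $(b,c)$ is a top pair. The claim follows from Lemma~\ref{energy}(a).

Deleting a pair from $P$ does not increase $\Phi$, by Lemma~\ref{energy}(c). So, by the minimality of $\abs P$, no pair has height $-Y$, and a vertex in at least $q_v$ top pairs is in no other pair. Call the pairs that are not top pairs \emph{inner}. Their heights lie in the interior of the interval. By \eqref{state}, a vertex that is in some inner pair is in more than $\delta m$ of them.

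If $(v,c)$ and $(v,c')$ are inner, we can change $\psi(y_{v,c})$ by $\tau$ and $\psi(y_{v,c'})$ by $-\tau$, for small $\tau$ of either sign. By $(*)$ and the minimality of $\Phi$, the derivative of $\cl(\mu^*)$ in $\tau$ vanishes. Hence
\begin{equation}\label{proportional}
g_{v,c}/\psi'(y_{v,c})\text{ is the same for all inner pairs containing }v.
\end{equation}
Since $\psi'$ varies by a factor of at most $2$, it follows that
\begin{equation}\label{spread}
g_{v,c}\le\pi g_v\quad\text{for all }(v,c)\in P.
\end{equation}

\medskip\noindent\emph{A direction of descent.}
Let $P_+=\{(v,c):g_{v,c}>0\}$ and $W=\{v:g_v>0\}$, and suppose that $W\neq\emptyset$. By \eqref{proportional}, $P_+$ consists of all inner pairs at the vertices of $W$. If $\omega^c_{ab}>0$, then $(a,c)$ and $(b,c)$ are in $P_+$. Sums over $c,a,b$ below run over these triples. On $\R^W$ define an inner product and a quadratic form by
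\[
\langle w,w'\rangle=\sum_vg_vw_vw_v'=\sum_{c,a,b}\omega^c_{ab}(w_aw_a'+w_bw_b'),\qquad E(w)=\sum_{c,a,b}\omega^c_{ab}(w_a-w_b)^2.
\]
Diagonalize $E$ with respect to this inner product. Let $U$ be the span of the eigenvectors with eigenvalue at most $\kappa/4$, and let $e_1,\dots,e_N$ be an orthonormal basis of $U$. Constants lie in $U$, so $N\ge1$.

For $h=(h_c)\in U^\Gamma$ and $(v,c)\in P_+$, put $\zeta_{v,c}=h_c(v)$ if $v\in A_c$, and $\zeta_{v,c}=-h_c(v)$ if $v\in B_c$. Define
\begin{gather*}
Z(h)=\sum_{v,c}g_{v,c}\zeta_{v,c}^2,\qquad D(h)=\sum_{c,a,b}\omega^c_{ab}(\zeta_{a,c}+\zeta_{b,c})^2,\\
R(h)_v=\frac1{g_v}\sum_{c,v'}\omega^c_{vv'}(\zeta_{v',c}-\zeta_{v,c})\quad(v\in W),
\end{gather*}
where $v'$ runs over the side of $(A_c,B_c)$ opposite to $v$. We claim that some $h$ satisfies
\begin{equation}\label{direction}
R(h)\perp U\quad\text{and}\quad D(h)+\frac4\kappa\norm{R(h)}^2-\kappa Z(h)<0.
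\end{equation}

Give $U^\Gamma$ the squared norm $\sum_c\norm{h_c}^2$. An orthonormal basis consists of the vectors $h^{c,i}$ that equal $e_i$ in position $c$ and $0$ elsewhere. The trace of $Z$ is $\sum_i\norm{e_i}^2=N$, and the trace of $D$ is $\sum_iE(e_i)\le\kappa N/4$. By the Cauchy--Schwarz inequality and \eqref{spread},
\[
g_vR(h^{c,i})_v^2\le\pi\sum_{v'}\omega^c_{vv'}(e_i(v)+e_i(v'))^2.
\]
The sum of the right side over $v$ and $c$ is at most $4\pi\norm{e_i}^2$. So the trace of $\norm R^2$ is at most $4\pi N\le\kappa^2N/16$.

Now restrict the three forms to the subspace $\{h:R(h)\perp U\}$, which has codimension at most $N$. They are positive semidefinite, so their traces do not increase. By \eqref{spread} all eigenvalues of $Z$ are at most $\pi$, so its trace remains at least $(1-\pi)N$. The restriction of the form in \eqref{direction} thus has trace at most
\[
\kappa N\left(\tfrac14+\tfrac14-1+\pi\right)<0.
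\]
This proves the claim. Fix such an $h$, and write $Z,D,R$ for the corresponding values.

\medskip\noindent\emph{The second-order condition.}
For $v\in W$ let $s_v=\sum_cg_{v,c}\zeta_{v,c}/g_v$, and put $\eta_{v,c}=\zeta_{v,c}-s_v$. Change the heights on $P_+$ to
\[
y_{v,c}(\tau)=y_{v,c}+\kappa^{-1}\ln(1+\kappa\tau\eta_{v,c}).
\]
Then $\psi(y_{v,c}(\tau))=\psi(y_{v,c})+\tau\psi'(y_{v,c})\eta_{v,c}$. Since $\sum_cg_{v,c}\eta_{v,c}=0$, it follows from \eqref{proportional} that $\sum_c\psi(y_{v,c}(\tau))$ is constant. So we have a state for all small $\tau$.

Regard $\cl$ as a smooth function of $(u,\tau)$. By \eqref{stationary} and $\sum_cg_{v,c}\eta_{v,c}=0$, the origin is a critical point. Let $Q$ be the quadratic form of the Hessian there. Using Lemma~\ref{energy}(b), the equality $y_{v,c}''(0)=-\kappa\eta_{v,c}^2$ and \eqref{stationary}, we get
\[
Q(u,\tau)\le\sum_{c,a,b}\omega^c_{ab}\bigl(u_a+u_b+\tau\eta_{a,c}+\tau\eta_{b,c}\bigr)^2-\kappa\tau^2\sum_{v,c}g_{v,c}\eta_{v,c}^2-\sum_{v\in V}(2g_v+4)u_v^2.
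\]
In particular $Q(u,0)\le-E(u|_W)-4\sum u_v^2<0$ for $u\ne0$. For $\tau=1$ put $w=u|_W-s$. Then $u_v+\eta_{v,c}=w_v+\zeta_{v,c}$ and $\sum g_{v,c}\eta_{v,c}^2=Z-\norm s^2$. We also have
\begin{gather*}
\sum_{c,a,b}\omega^c_{ab}(w_a+w_b)^2-2\norm w^2=-E(w),\\
\sum_{c,a,b}\omega^c_{ab}(\zeta_{a,c}+\zeta_{b,c})(w_a+w_b)-2\langle s,w\rangle=\langle R,w\rangle.
\end{gather*}
Expanding the squares therefore gives
\[
Q(u,1)\le D+2\langle R,w\rangle-E(w)-\kappa Z-(2-\kappa)\norm s^2.
\]
Let $w'$ be the component of $w$ orthogonal to $U$. As $R\perp U$,
\[
2\langle R,w\rangle-E(w)\le2\norm R\norm{w'}-\frac\kappa4\norm{w'}^2\le\frac4\kappa\norm R^2.
\]
By \eqref{direction}, $Q(u,1)<0$ for every $u$. Hence $Q$ is negative definite, and the origin is a strict local maximum of $\cl$ in $(u,\tau)$. By $(*)$, the states with small $\tau\ne0$ have smaller potential. This contradiction shows that $W=\emptyset$.

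\medskip\noindent\emph{Removing the discounts.}
All $g_{v,c}$ vanish. By Lemma~\ref{energy}(a) and (e), all the discounted conflict functions vanish. For $T\subseteq P$ let
\[
p(T)=\sum_c\nu_c(\{v:(v,c)\in T\}),
\]
and let $q(T)$ be the number of distinct vertices occurring in $T$. We have just seen that $p(T)\le x(T)$, and $x(T)\le q(T)$ by \eqref{budget}. Theorem~\ref{sandwich} gives an integer vector $x'$ on $P$ between $p$ and $q$. In particular $x'\ge0$, and $\sum_cx'_{v,c}\le1$ for every $v$. Put
\[
I_c=\{v:(v,c)\in P,\ x'_{v,c}=0\}.
\]
Then $\nu_c(I_c)=0$. Each vertex $v$ lies in at least $q_v-1\ge m_v/2-3\delta m$ of these sets, since $\delta m\ge1$.
\end{proof}

\section{Fractional covers}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{rounding}]
We represent each $F_i$ by a long list of faces, and halve the lists until one face remains in each. For $j\ge0$ put
\[
m_j=\lceil2^{j+1}t\rceil,\qquad\delta_j=\frac{\varepsilon\,2^{-j/10}}{270}.
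\]
With these values, the right side of \eqref{mlarge} is
\[
O\bigl(\varepsilon^{-5}2^{j/2}(j+1)^2\ln^2(kt)\bigr)=O\bigl(2^j\varepsilon^{-5}\ln^2(kt)\bigr).
\]
The hypothesis on $t$ makes $\varepsilon^5t/\ln^2(kt)$ larger than any given constant once $K$ is large enough. So for a suitable absolute $K$, the inequality \eqref{mlarge} holds for all $j$, and $t\ge1$.

Take $J$ large. The $i$th list contains $\lfloor2^J\Pr(F_i=f)\rfloor$ copies of each face $f\in C_i$, and is filled up to length $2^J$ with empty faces. Over all lists, every vertex lies in at least $\alpha_J2^Jt$ faces, where $\alpha_J=1-\varepsilon/2$.

Suppose that the lists have length $2^{j+1}$, and that every vertex lies in at least $\alpha_{j+1}2^{j+1}t$ of their faces, where $\alpha_{j+1}\le1$. Split each list into pairs of faces. Let $p_v$ be the number of pairs in which both faces contain $v$, and $m_v$ the number in which exactly one does. If $m_v>m_j$, delete $v$ from some of the latter pairs so that $m_v=m_j$. In all cases $2p_v+m_v\ge\alpha_{j+1}2^{j+1}t$.

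For a pair $c=(f,f')$ of matchings of the polymatroid $r$, put $A_c=f\setminus f'$, $B_c=f'\setminus f$ and
\[
\nu_c(S)=k\abs{S\cup(f\cap f')}-r\bigl(S\cup(f\cap f')\bigr).
\]
This is an integer-valued $k$-bounded conflict function on $(A_c,B_c)$. Apply Theorem~\ref{pairs}, with $m_j$ and $\delta_j$, to the pairs from all the lists together. Replace each pair $c$ by the set $I_c\cup(f\cap f')$, which is a matching of $r$. The lists now have length $2^j$. As $m_j\le3\cdot2^jt$, each vertex $v$ lies in at least
\[
p_v+\frac{m_v}2-3\delta_jm_j\ge(\alpha_{j+1}-9\delta_j)2^jt
\]
of their faces. So we can continue with $\alpha_j=\alpha_{j+1}-9\delta_j$. Since $\sum_{j\ge0}2^{-j/10}<15$, we end with one face in each list and with $\alpha_0\ge1-\varepsilon$.
\end{proof}

\begin{proof}[Proof of the upper bound on $n_{\cm_k}(b)$]
Let $F_i$ be uniformly distributed on $b$ faces of $C_i$ that cover $V$. If $n\ge32Kb\ln^2(2k)$, then Theorem~\ref{rounding} applies with $\varepsilon=1/2$ and $t=n/b$. It gives faces that cover every vertex.
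\end{proof}

\begin{proof}[Proof of Corollary~\ref{lists}]
Let $C$ be the matching complex of $r$, and let $F$ be a random face containing each vertex with probability at least $1/\rho^*(C)$. For each color $i$, let $V_i$ be the set of vertices whose list contains $i$. The matchings of the $k$-polymatroid $S\mapsto r(S\cap V_i)$ are the faces of $C$ contained in $V_i$. Apply Theorem~\ref{rounding} to these polymatroids, with $F_i=F\cap V_i$.
\end{proof}

\begin{remark}
The two bounds in Theorem~\ref{main} differ by a factor of $\log\log k$, and we have not closed this gap. The proof of Theorem~\ref{rounding} shows existence only. We do not know whether the faces can be found in polynomial time.
\end{remark}

\begin{thebibliography}{ABCHJ20}

\bibitem[ABCHJ20]{ABCHJ}
R.~Aharoni, E.~Berger, M.~Chudnovsky, F.~Havet, and Z.~Jiang.
Cooperative colorings of trees and of bipartite graphs.
{\em Electron. J. Combin.}, 27(1), 2020.

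\bibitem[ABGK25]{ABGK}
R.~Aharoni, E.~Berger, H.~Guo, and D.~Kotlar.
Coloring, list coloring, and fractional coloring in intersections of matroids.
{\em Combinatorica}, 45, Article 46, 2025.

\bibitem[ABZ12]{ABZ}
R.~Aharoni, E.~Berger, and R.~Ziv.
The edge covering number of the intersection of two matroids.
{\em Discrete Math.}, 312(1):81--85, 2012.

\bibitem[AK98]{AK}
N.~Alon and M.~Krivelevich.
The choice number of random bipartite graphs.
{\em Ann. Comb.}, 2(4):291--297, 1998.

\bibitem[ATV97]{ATV}
N.~Alon, Zs.~Tuza, and M.~Voigt.
Choosability and fractional chromatic numbers.
{\em Discrete Math.}, 165/166:31--38, 1997.

\bibitem[BCCLR26]{BCCLR}
K.~B\'erczi, K.~Chandrasekaran, C.~Chekuri, S.~Liu, and R.~Ravi.
Approximate covering and packing in polymatroids.
arXiv:2612.37601.

\bibitem[BF81]{BF}
J.~Beck and T.~Fiala.
``Integer-making'' theorems.
{\em Discrete Appl. Math.}, 3(1):1--8, 1981.

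\bibitem[BMS24]{BMS}
P.~Bradshaw, B.~Mohar, and L.~Stacho.
Bipartite graphs are $(\frac45-\varepsilon)\frac{\Delta}{\log\Delta}$-choosable.
Preprint, 2024.

\bibitem[CVZ10]{CVZ}
C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen.
Dependent randomized rounding via exchange properties of combinatorial structures.
In {\em Proc. FOCS}, pages 575--584, 2010.

\bibitem[Fra82]{Frank}
A.~Frank.
An algorithm for submodular functions on graphs.
{\em Ann. Discrete Math.}, 16:97--120, 1982.

\bibitem[Kat26]{Kat}
T.~Kathuria.
Preprint on the higher rank Kadison--Singer problem, 2026. Cited from memory; no result from it is used.

\bibitem[Lov83]{Lov}
L.~Lov\'asz.
Submodular functions and convexity.
In {\em Mathematical Programming: The State of the Art}, pages 235--257. Springer, 1983.

\bibitem[MOS13]{MOS}
E.~Mossel, K.~Oleszkiewicz, and A.~Sen.
On reverse hypercontractivity.
{\em Geom. Funct. Anal.}, 23(3):1062--1097, 2013.

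\bibitem[Nas51]{Nash}
J.~Nash.
Non-cooperative games.
{\em Ann. of Math.}, 54(2):286--295, 1951.

\bibitem[PV23]{PV}
L.~Pesenti and A.~Vladu.
Discrepancy minimization via regularization.
In {\em Proc. SODA}, 2023.

\bibitem[YY26]{YY}
J.~Yu and G.~Yu.
A counterexample to the Alon--Krivelevich conjecture and a new lower bound for choosability of bipartite graphs.
arXiv:2610.42094.

\end{thebibliography}
\end{document}
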